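\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{remark}[1][Remarks]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Secant Varieties of Latent Class Models Are\\ Almost Never Cohen--Macaulay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Zariski closure of a latent class model is a secant variety of a Segre embedding or, in the symmetric case, of a Veronese embedding. It has been conjectured that all varieties in these two families are arithmetically Cohen--Macaulay. We disprove both conjectures and show that failure is the rule. For tables with $N$ cells and $s$ parameters per class, the $r$-th secant variety is neither normal nor Cohen--Macaulay whenever $5\le r\le N/s-6s$, which leaves at most $7s+4$ proper secant varieties. A similar statement holds for forms of degree at least three in at least four variables. Our smallest example has format $3\times4\times5$ and $r=5$. The proofs start from a phenomenon seen in the ``100 Swiss Francs'' problem, where a symmetric table has several isolated solutions. Here the solutions determine different branches of the secant variety, and we show that the branches meet in codimension at least two.
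\end{abstract}

\tableofcontents

\section{Introduction}

A latent class model writes a contingency table as a sum of $r$ tables of rank one. Its Zariski closure is the $r$-th secant variety of a Segre embedding. Symmetric tables, or equivalently homogeneous polynomials, lead in the same way to Veronese embeddings. The equations of these varieties are known in few cases, and one of the main tools for finding them is the Cohen--Macaulay property. \citet{LW07} established this property for three-way tables with $r=3$, for four-way tables with $r=2$, and for $2\times b\times c$ tables with any $r$. See also \citet{Kanev99} and \citet{MOZ15} for $r=2$, \citet{OS16} for five binary variables, and \citet{CLPS25} for sufficiently positive embeddings. \citet{Oeding16} collects the known cases, adds further ones, and states the conjecture that \emph{all secant varieties of Segre products are arithmetically Cohen--Macaulay}. The corresponding conjecture for Veronese embeddings goes back to \citet{Geramita96}. We know of no earlier counterexample to either one.

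Our approach comes from \citet{FHRZ07}, who use secant varieties to study maximum likelihood estimation. They distinguish two reasons why a table may have more than one explanation. The first is a deficiency in the dimension of the model, which affects every table. The second is a symmetry of the particular table, which can permute finitely many separate solutions, as it permutes the three best fits they find in the 100 Swiss Francs problem. We apply the second mechanism to exact decompositions. If a table has several isolated decompositions while a general table of the same rank has only one, then several branches of the secant variety pass through it.

It is known that extra decompositions can force a singularity. This is the reason for the smoothness hypothesis in the identifiability criterion of \citet{COV14}, and \citet{FH21} use non-identifiability to find singular points of secant varieties of Veronese embeddings. Our statements about normality are close in spirit to these works. The Cohen--Macaulay property needs more, because a Cohen--Macaulay variety, such as a hypersurface, may well cross itself. It can do so only in codimension one. We must therefore control every branch through the point, including those that arise from diverging sequences of decompositions.

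This article has two aims. The first is to give an explicit counterexample whose branches can all be listed by hand. The second is to prove that both conjectures fail for almost every value of $r$, including values far beyond those for which any equations of the secant variety are known. The second part uses symmetry again, this time under relabelling of the latent classes.

Section 2 fixes the notation and states the results, and Section 3 describes the local geometry. Section 4 constructs tables with several decompositions and contains the first counterexample. The general theorems are proved in Section 5.

\section{Secant Varieties for Contingency Tables}

We work over $\CC$ and treat two settings together, always with $k\ge3$. For \emph{general tables},
\[
V=\CC^{d_1}\otimes\cdots\otimes\CC^{d_k},\qquad N=\prod_i d_i,\qquad s=1+\sum_i(d_i-1),
\]
where all $d_i\ge2$, and $X\subset V$ is the set of nonzero tensors of rank one. For \emph{forms},
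\[
V=S^k\CC^n,\qquad N=\binom{n+k-1}{k},\qquad s=n,
\]
and $X$ is the set of nonzero powers $\ell^k$. In both settings $\dim V=N$ and $X$ is smooth of dimension $s$. The connected group $G=\prod_i \mathrm{GL}_{d_i}$, respectively $G=\mathrm{GL}_n$, acts transitively on $X$ and irreducibly on $V$.

A tuple $\bx=(x_1,\ldots,x_r)\in X^r$ is a \emph{decomposition} of its sum. Two decompositions are \emph{different} if they are not reorderings of each other. Let $Y_r\subset V$ be the closure of the set of all these sums. It is the affine cone over the $r$-th secant variety, and the two conjectures assert that $Y_r$ is Cohen--Macaulay.

\begin{theorem}\label{thm:segre}
For general tables, $Y_r$ has a nonzero point at which it is neither normal nor Cohen--Macaulay in each of the following cases:
\begin{itemize}
\item[(a)] the format is arbitrary and $5\le r\le N/s-6s$;
\item[(b)] the format is $a\times b\times c$ with $a,b\ge3$, and $5\le r\le\min\{c,\,ab-a-b\}$.
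\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:veronese}
Put $r_3=9$ and $r_k=2k$ for $k\ge4$. For forms of degree $k$ in $n$ variables, $Y_r$ has a nonzero point at which it is neither normal nor Cohen--Macaulay in each of the following cases:
\begin{itemize}
\item[(a)] $n\ge4$ and $r_k\le r\le N/n-r_kn$;
\item[(b)] $k=4$, $n\ge5$ and $r=8$.
\end{itemize}
\end{theorem}

Since the point is nonzero, the projective secant variety is not even locally Cohen--Macaulay. Counting parameters shows that $Y_r\ne V$ for $r<N/s$, and \citet{BC23} prove that $Y_r=V$ for $r\ge N/s+s$. Hence at most $7s+4$ proper secant varieties of a Segre product are normal or Cohen--Macaulay. This is a vanishing proportion when $N/s^2\to\infty$, for instance for cubical tables with many levels or binary tables with many variables. For forms the proportion vanishes when $n\ge 4$ and $N/(kn^2)\to\infty$. Table \ref{tab:ranges} gives some values.

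\begin{table}[ht]
\caption{Values of $r$ covered by Theorems \ref{thm:segre} and \ref{thm:veronese}.}
\label{tab:ranges}
\centering
\begin{tabular}{||l|r|r|c||}\hline
Format & $s$ & $\lfloor N/s\rfloor$ & Not normal, not Cohen--Macaulay\\\hline
$3\times4\times5$ & 10 & 6 & $r=5$\\
$5\times5\times15$ & 23 & 16 & $5\le r\le15$\\
$1000\times1000\times1000$ & 2998 & 333555 & $5\le r\le315567$\\
10 binary variables & 11 & 93 & $5\le r\le27$\\
16 binary variables & 17 & 3855 & $5\le r\le3753$\\
forms, $k=4$, $n=5$ & 5 & 14 & $r=8$\\
forms, $k=10$, $n=10$ & 10 & 9237 & $20\le r\le9037$\\\hline
\end{tabular}
\end{table}

The bound $ab-a-b$ in Theorem \ref{thm:segre}(b) is within one of the best possible. For $ab-a-b+2\le r\le c$, the variety $Y_r$ consists of all $ab\times c$ matrices of rank at most $r$ \citep[see][]{CGG08}, so it is normal and Cohen--Macaulay.

\section{Geometric Description of the Branches}\label{sec:geom}

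Let $T_x\subset V$ be the tangent space to $X$ at $x$. For general tables, choose bases in which $x$ is a cell, that is, a product of basis vectors. Then $T_x$ is spanned by the cells within Hamming distance one of $x$. For forms, $T_{\ell^k}=\ell^{k-1}\cdot\CC^n$. We write $\spn{\bx}$ for the linear span of a tuple, and $T(\bx)=\sum_jT_{x_j}$.

We call $\bx$ \emph{regular} if $\dim T(\bx)=rs$, that is, if the Jacobian of the sum map has full rank at $\bx$. In that case $\dim Y_r=rs$, and the sum map embeds a neighborhood of $\bx$ as a submanifold of this dimension contained in $Y_r$. So a regular decomposition of $z$ determines a smooth \emph{branch} of $Y_r$ at $z$, meaning an irreducible component of the analytic germ.

\begin{lemma}[\citealp{Hartshorne62}]\label{lem:hartshorne}
Suppose that the branches of an irreducible variety $Y$ at $z$ can be divided into two nonempty groups whose unions meet in codimension $p\ge2$. Then the local ring of $Y$ at $z$ has depth at most $\dim Y-p+1$. It is neither Cohen--Macaulay nor normal.
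\end{lemma}

\begin{proof}
The algebraic and analytic local rings have the same completion, hence the same depth and dimension, and one is normal if and only if the other is. The analytic ring $A$ is not a domain, so it is not normal. Let $I$ be the ideal of the intersection. Since $\operatorname{Spec}A\setminus V(I)$ is disconnected, Hartshorne's connectedness theorem gives $\operatorname{depth}_IA\le1$. Finally, $\operatorname{depth}A\le\operatorname{depth}_IA+\dim A/I$.
\end{proof}

We follow decompositions through a \emph{flattening} $V\subset\bar V\otimes W$, under which each $x\in X$ becomes a product $\bar x\otimes\gamma$. For general tables, $W$ is one of the $k$ factors and $\bar V$ is the product of the others. For forms, $\bar V=S^{k-1}\CC^n$ and $W=\CC^n$, except that for Theorem \ref{thm:veronese}(b) we take $\bar V=W=S^2\CC^n$. The symbols $\bar X,\bar N,\bar s$ and $T_{\bar x}$ refer to $\bar V$, and $\bar\bx=(\bar x_1,\ldots,\bar x_r)$.

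\begin{lemma}\label{lem:regular}
(i) A regular tuple stays regular when one of the $d_i$, or $n$, is increased, and when a further factor is added to a general table.

(ii) For general tables, $\bx$ is regular if $\gamma_1,\ldots,\gamma_r$ are independent and the sum $T_{\bar x_j}+\sum_{i\ne j}\spn{\bar x_i}$ is direct for every $j$.
\end{lemma}

\begin{proof}
(i) Let $W$ be the space being enlarged, regarding a new factor as having dimension one at first. The space $T_{x_j}$ contains the product of $\bar x_j$ with any vector of $W$, so regularity implies that the $\bar x_j$ are independent. A new basis vector $e$ adds to $T_{x_j}$ the product of $\bar x_j$ with $e$. These $r$ products are independent modulo the old space $V$.

(ii) Consider a relation $\sum_j(t_j\otimes\gamma_j+\bar x_j\otimes w_j)=0$ with $t_j\in T_{\bar x_j}$. Reducing modulo $\spn{\bar\bx}\otimes W$ gives $t_j\in\spn{\bar\bx}$, and hence $t_j\in\spn{\bar x_j}$. So the $j$-th term lies in $\bar x_j\otimes W$, and all terms vanish.
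\end{proof}

\begin{lemma}\label{lem:limit}
Let $M\subset\bar V$ be a subspace of dimension $r$ that contains only finitely many points $p$ of $\bar X$ up to scale. Suppose that any $r$ of them are independent and that $M\cap T_p=\spn p$ for each of them. Let $\bx^{(m)}\in X^r$ be tuples whose sums converge to $w$, and such that the spaces $\spn{\bar\bx^{(m)}}$ have dimension $r$ and converge to $M$. Then along a subsequence $x_j^{(m)}\to p_j\otimes\gamma_j$, where $p_1,\ldots,p_r$ are distinct points among the above and the $\gamma_j$ are determined by $w=\sum_jp_j\otimes\gamma_j$.
\end{lemma}

\begin{proof}
Along a subsequence the points $\bar x^{(m)}_j$ converge in the smooth projective variety $\PP\bar X$, and their limits lie in $M$. If two of them had the same limit $p$, a limit of the lines joining them would be a tangent line at $p$ contained in $\PP M$, which is excluded. After rescaling, the $\bar x_j^{(m)}$ therefore converge to independent vectors $p_j$. Convergence of $\sum_j\bar x^{(m)}_j\otimes\gamma^{(m)}_j$ then forces convergence of each $\gamma_j^{(m)}$.
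\end{proof}

\section{Examples with Several Decompositions}

\subsection{A Symmetric $3\times3\times5$ Table}\label{sec:six}

A general $3\times3\times5$ table has six decompositions of length five \citep[see][]{tenBerge04}. In the following table they form one orbit of a symmetry group, and all the properties we need can be checked directly. With indices modulo $3$, let $p_1,\ldots,p_6$ be the matrices
\[
(e_i+e_{i+1})\otimes(e_i-e_{i+1}),\qquad (e_i-e_{i+1})\otimes(e_i+e_{i+1}),\qquad i=1,2,3.
\]
Cyclic shifts and sign changes of the $e_i$, applied to rows and columns simultaneously, permute these matrices transitively. The two matrices with index $i$ have sum $2(e_i\otimes e_i-e_{i+1}\otimes e_{i+1})$ and difference $2(e_{i+1}\otimes e_i-e_i\otimes e_{i+1})$. So the $p_j$ span the five-dimensional space $M_0$ of matrices with trace zero and skew-symmetric off-diagonal part. Their only relation is $\sum_jp_j=0$, and any five of them are independent.

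There are no other rank one matrices in $M_0$, up to scale. Indeed, $\alpha\otimes\beta\in M_0$ means that
\[
\alpha_i\beta_j+\alpha_j\beta_i=0\quad(i\ne j),\qquad \sum_i\alpha_i\beta_i=0.
\]
If $\alpha$ has one or three nonzero coordinates, these equations give $\beta=0$. If it has two, say $\alpha_3=0$, then $\beta$ is a multiple of $(\alpha_1,-\alpha_2,0)$ and $\alpha_1^2=\alpha_2^2$. The Segre variety $\PP^2\times\PP^2\subset\PP^8$ has dimension $4$ and degree $6$, and it meets $\PP M_0=\PP^4$ in exactly six points. By B\'ezout's theorem the intersection is transversal:
\begin{equation}\label{eq:transversal}
M_0\cap T_{p_j}=\spn{p_j},\qquad j=1,\ldots,6.
\end{equation}
These statements remain true when the matrices are padded with zero rows and columns.

Let $\gamma_1,\ldots,\gamma_6$ span $\CC^5$ and have sum zero. Every permutation of them is induced by a linear map, so the table $z_0=\sum_jp_j\otimes\gamma_j$ inherits the symmetries above. Since $\sum_jp_j=0$,
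\begin{equation}\label{eq:six}
z_0=\sum_{j\ne i}p_j\otimes(\gamma_j-\gamma_i),\qquad i=1,\ldots,6.
\end{equation}
By (\ref{eq:transversal}) and Lemma \ref{lem:regular}, these six decompositions are regular, in this format and in every larger one.

\subsection{The First Counterexample}

In format $3\times3\times5$ the variety $Y_5$ is the whole space, and the six decompositions give the same branch. One additional level separates them.

\begin{proposition}\label{prop:six}
Consider the format $a\times b\times c$ with $a,b\ge3$, $a+b\ge7$ and $c\ge5$. Then $Y_5$ has exactly six branches at $z_0$. They are smooth, and any two meet in codimension at least $2(a+b-6)$. In particular, $Y_5$ is neither normal nor Cohen--Macaulay at $z_0$, and its dimension exceeds its depth there by at least $2(a+b)-13$.
\end{proposition}

\begin{proof}
Let $B_1,\ldots,B_6$ be the branches given by (\ref{eq:six}). If they did not cover $Y_5$ near $z_0$, there would be tuples $\bx^{(m)}$, with $\bar\bx^{(m)}$ independent, whose sums lie outside $\bigcup_iB_i$ and tend to $z_0$. Any limit $M$ of the spaces $\spn{\bar\bx^{(m)}}$ satisfies $z_0\in M\otimes\CC^c$, so $M=M_0$. By Lemma \ref{lem:limit}, a subsequence converges to one of the decompositions (\ref{eq:six}), a contradiction.

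Now let $w\in B_i\cap B_l$ be close to $z_0$, with $i\ne l$. The slices of $w$ span a five-dimensional space. It contains the five matrices $\alpha_j\otimes\beta_j$, $j\ne i$, of the decomposition belonging to $B_i$. It also contains a matrix $\alpha_i\otimes\beta_i$ close to $p_i$, taken from the decomposition belonging to $B_l$. Any five of these six matrices are independent, so there is a relation $\sum_j\lambda_j\alpha_j\otimes\beta_j=0$ with all $\lambda_j\ne0$. By Sylvester's rank inequality,
\[
\dim\spn{\alpha_1,\ldots,\alpha_6}+\dim\spn{\beta_1,\ldots,\beta_6}\le6.
\]
Both dimensions are at least $3$ by semicontinuity, so both equal $3$. Five vectors in $\CC^a$ span at most three dimensions on a set of codimension $2(a-3)$. Hence $B_i\cap B_l$ has codimension at least $2(a-3)+2(b-3)$ in $B_i$, and Lemma \ref{lem:hartshorne} applies.
\end{proof}

\begin{example}
The crossing also occurs among probability distributions. After changes of sign and of real bases, we may assume that the factors of all the $p_j$ are strictly positive. The relation then has coefficients of both signs, so after renumbering it reads $p_2=p_1+\sum_{j\ge3}\epsilon_jp_j$ with $\epsilon_j=\pm1$. Choose independent positive vectors $\eta_2,\ldots,\eta_6$ with $\eta_j-\eta_2$ positive for $j\ge3$. Then
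\[
\sum_{j\ge2}p_j\otimes\eta_j=p_1\otimes\eta_2+\sum_{j\ge3}p_j\otimes(\eta_j+\epsilon_j\eta_2).
\]
After normalization this is a strictly positive $3\times4\times5$ table with two five-class representations, each having nonsingular Fisher information. It lies in the $G$-orbit of $z_0$, so two sheets of the latent class model cross there.
\end{example}

\subsection{Binary Tables and Forms}\label{sec:seeds}

For the remaining formats we use two published results. A general $2\times2\times2\times2\times2$ tensor of rank $5$ has exactly two decompositions \citep{BC13}. A general cubic of rank $9$ in six variables has exactly two decompositions \citep[Theorem 1.1]{COV17}. In both cases the sum map is generically finite, so both decompositions of a general point are regular. For higher degrees we use the familiar pair of secant spaces to an elliptic normal curve \citep[see][]{CC06}.

\begin{lemma}\label{lem:elliptic}
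For every $k\ge4$, some form of degree $k$ in four variables has two different regular decompositions of length $2k$. For $k=4$, the squares of the eight linear forms in either decomposition are independent.
\end{lemma}

\begin{proof}
View linear forms as points of $\PP^3$ and $V^*$ as the polynomials of degree $k$ on $\PP^3$. A tuple is regular exactly when these polynomials can take arbitrary values and first derivatives at its points. Let $C=\{Q_1=Q_2=0\}$ be a smooth intersection of two quadrics. It is an elliptic curve, and the polynomials of degree $m$ restrict onto $H^0(\OO_C(m))$ for every $m$.

Choose a line bundle $L$ of degree $2k$ with $L^2\not\cong\OO_C(k)$. The bundle $L'=\OO_C(k)\otimes L^{-1}$ has the same two properties. Take disjoint reduced divisors $D\in|L|$ and $D'\in|L'|$. By Riemann--Roch, the $4k$ points of $D+D'$ impose $4k-1$ conditions on $H^0(\OO_C(k))$, and so do any $4k-1$ of them. Their $k$-th powers thus satisfy a relation with all coefficients nonzero. This gives two decompositions of one form, supported on $D$ and on $D'$.

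We have $H^1(\OO_C(k)(-2D))=0$, so values and derivatives along $C$ can be prescribed on $D$. The bundle $\OO_C(k-2)(-D)$ has degree $2k-8\ge0$ and is nontrivial, so its $H^1$ also vanishes. Polynomials $F_1,F_2$ of degree $k-2$ can therefore take arbitrary values on $D$, and adding $Q_1F_1+Q_2F_2$ adjusts the two normal derivatives freely. This proves regularity and, for $k=4$, the last claim. The same argument applies to $D'$.
\end{proof}

\section{On Branches That Meet in Codimension One}

\subsection{Introduction and Motivation}

Adding general rank one terms to the examples above gives points with two regular decompositions of any length in our range. However, the proof of Proposition \ref{prop:six} read the space $\spn{\bar\bx}$ off the table itself, and this is impossible once $r>\dim W$. We will recover that space by differentiating along a hypersurface in which two branches are supposed to meet. This is in the spirit of the study of contact loci by \citet{CC02}. Their arguments concern general tuples, whereas ours must apply at a general point of an arbitrary hypersurface. We need two properties of tuples, and both must hold outside codimension two.

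A tuple $\by\in\bar X^r$ is \emph{clean} if it is independent, its span contains no points of $\bar X$ other than multiples of the $y_j$, and $\spn\by\cap T_{y_j}=\spn{y_j}$ for all $j$.

The second property involves the second fundamental form $\II_x\colon T_x\times T_x\to V/T_x$. Recall that if $x(\tau)$ is a curve in $X$ through $x$ and $v(\tau)\in T_{x(\tau)}$, then
\begin{equation}\label{eq:II}
v'(0)\equiv\II_x\bigl(v(0),x'(0)\bigr)\pmod{T_x}.
\end{equation}
This symmetric bilinear form descends to $E=T_x/\spn x$. For general tables $E=\bigoplus_iE_i$ with $\dim E_i=d_i-1$. The value $\II_x(v,u)$ lies in $\bigoplus_{i<j}E_i\otimes E_j$ and has components $v_i\otimes u_j+u_i\otimes v_j$. For forms, $\II_x$ is a nonzero multiple of the product $E\times E\to S^2E$.

A tuple $\bx$ is \emph{curved} if it is regular and, for every $j$ and every $v\in T_{x_j}\setminus\spn{x_j}$, the linear map
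\begin{equation}\label{eq:curved}
\II_{x_j}(v,\cdot)\colon T_{x_j}\longrightarrow V/T(\bx)
\end{equation}
has rank at least $3$. Both properties define constructible sets.

\subsection{Symmetrization and Some Consequences}

The first lemma is a form of the stationarity lemma of \citet{BC23}, who build on work of {\AA}dlandsvik and Nenashev. We repeat their argument.

\begin{lemma}\label{lem:BC}
Let $U\subset V$ have dimension $u\ge s$, and let $t+u\le N/s$. Then the sum $U+T_{y_1}+\cdots+T_{y_t}$ is direct for general $\by\in X^t$.
\end{lemma}

\begin{proof}
Let $a_j=\dim (U\cap T(\by))$ for general $\by\in X^j$, and suppose that $0<a_j=a_{j+1}$. Take $2j$ general points and slide a window of $j$ consecutive points along them. Two successive windows give the same intersection with $U$, because both intersections lie in the one for $j+1$ points, which has the same dimension. The first and last windows are disjoint. Hence one fixed subspace $I\ne0$ lies in $T(\by)$ for all general $\by\in X^j$. For such a $\by$ we get $gI\subset T(\by)$ for general $g\in G$, and so for all $g$. Irreducibility gives $T(\by)=V$, and thus $j\ge N/s$.

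If $a_t>0$, it follows that $a_t<a_{t+1}<\cdots<a_{t+u}$, contradicting $a_{t+u}\le u$. So $a_t=0$. Applying this with a tangent space in place of $U$ shows that the $T_{y_j}$ are also independent of each other.
\end{proof}

The next lemma improves ``general'' by one codimension. If directness fails on a hypersurface, it also fails on all relabellings of that hypersurface, and there are too many of these. Put $\kappa=1$ for general tables and $\kappa=k-1$ for forms.

\begin{lemma}\label{lem:symm}
Suppose that $U+T_{y_1}+\cdots+T_{y_R}$ is direct for general $\by\in X^R$, where $R\ge\kappa s+2$. Let $t<R$. Then every irreducible hypersurface in $X^t$ on which $U+T_{y_1}+\cdots+T_{y_t}$ is not direct is defined by a condition on just one of the points.
\end{lemma}

\begin{proof}
Describe each point by its factor vectors, or by $\ell$ in the case of forms. For general $y$, the space $T_y$ has a basis of $s$ tensors, each obtained by replacing one factor of $y$ by a fixed vector. These have degree at most $\kappa$ in each factor vector. Form a matrix from a basis of $U$ and these tensors for $y_1,\ldots,y_R$, and let $F$ be a nonzero maximal minor. Then $F$ has degree at most $\kappa s$ in each factor vector, and it vanishes wherever the sum is not direct.

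The given hypersurface is a component of a set invariant under rescaling the points, so it is defined by an irreducible multihomogeneous polynomial $f$. Suppose that $f$ involves exactly $q\ge2$ points, and say that it involves the factor vector $v$ of $y_1$. Keep $y_1$ fixed and relabel the other $q-1$ points by any $(q-1)$-element subset of $\{2,\ldots,R\}$. Each resulting polynomial divides $F$ and involves $v$. No two are proportional, since they involve different points. Therefore
\[
\kappa s\ \ge\ \binom{R-1}{q-1}\ \ge\ R-1,
\]
a contradiction.
\end{proof}

For general tables, order the factors so that $d_1\le\cdots\le d_k$. Then $s\ge d_{k-1}+d_k$, and so $s^2\ge4d_{k-1}d_k$. The hypothesis of Theorem \ref{thm:segre}(a) implies $N\ge6s^2$, and hence
\begin{equation}\label{eq:large}
d_1\cdots d_{k-2}\ge24.
\end{equation}

\begin{proposition}\label{prop:curved}
Under the hypothesis of Theorem \ref{thm:segre}(a) or \ref{thm:veronese}(a), the tuples that are not curved have codimension at least two in $X^r$.
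\end{proposition}

\begin{proof}
Fix $x\in X$. We first choose $E_0\subset E$ of dimension at most $4$ on which $\II_x(v,\cdot)$ has rank at least $3$ for every nonzero $v\in E$. For forms, any three-dimensional subspace will do. For general tables, the formula for $\II_x$ shows that the kernel of $\II_x(v,\cdot)$ is $E_i$ if $v\in E_i$, and has dimension at most one otherwise. By (\ref{eq:large}), each $E_i$ has codimension at least $3$ in $E$, so a general four-dimensional subspace will do.

Let $U\supset T_x$ be the preimage in $V$ of the span of $\II_x(E,E_0)$. Then $\dim U\le5s$. If the sum
\begin{equation}\label{eq:direct}
U+T_{x_2}+\cdots+T_{x_r}
\end{equation}
is direct, then $(x,x_2,\ldots,x_r)$ is regular and satisfies the rank condition on (\ref{eq:curved}) for $j=1$.

Let $\Delta\subset X^{r-1}$ be the closure of the set of $(x_2,\ldots,x_r)$ for which this last conclusion fails. By transitivity of $G$ and symmetry in the indices, it is enough to show that $\Delta$ has codimension at least two. The sum (\ref{eq:direct}) is not direct anywhere on $\Delta$.

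Put $R=\lfloor N/s\rfloor-5s$. For general tables $R\ge r+s$, and for forms $R\ge r+(r_k-5)s$. In both cases $R\ge r+\kappa s$. Lemma \ref{lem:BC} shows that $\Delta\ne X^{r-1}$ and that Lemma \ref{lem:symm} applies. So a component of $\Delta$ of codimension one has the form $\{x_2\in\Gamma\}$, after relabelling, for an irreducible hypersurface $\Gamma\subset X$.

The stabilizer of the line $\spn x$ in $G$ is connected and preserves $\Delta$, so it preserves $\Gamma$. Its orbits in $\PP X$ are determined by the set of factors in which a point is proportional to $x$. An orbit of codimension one exists only for general tables, and consists of the points that agree with $x$ in exactly one factor, which must be binary. By (\ref{eq:large}), we then have $k\ge5$, or else $k=4$, $d_1=2$ and $d_2\ge12$.

We claim that $U\cap T_{x_2}=0$ for general $x_2\in\Gamma$. Choose bases in which $x$ and $x_2$ are cells, at distance $k-1$. The space $U$ lies in the span of the cells within distance two of $x$, which settles the case $k\ge5$. If $k=4$, just three of these cells lie in $T_{x_2}$. Their classes modulo $T_x$ are $\xi_i\otimes\xi_j\in E_i\otimes E_j$ for $2\le i<j\le4$, where $\xi_i$ is the class of the $i$-th factor of $x_2$. Let $E_i'$ be the projection of $E_0$ to $E_i$. The projection to $(E_i/E_i')\otimes(E_j/E_j')$ kills $U/T_x$. It does not kill $\xi_i\otimes\xi_j$, because $\xi_i,\xi_j$ are general and $\dim E_i,\dim E_j>4$. This proves the claim.

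Lemma \ref{lem:BC}, applied to $U\oplus T_{x_2}$ of dimension at most $6s$, now shows that (\ref{eq:direct}) is direct for general $x_3,\ldots,x_r$. This contradicts $\{x_2\in\Gamma\}\subset\Delta$.
\end{proof}

We turn to cleanness, which requires a version of the trisecant lemma valid in codimension one.

\begin{proposition}\label{prop:clean}
Let $\bar V$ be one of the following: the $a\times b$ matrices with $a,b\ge3$ and $a+b\ge7$; general tables with at least three factors; quadratic forms in $n\ge5$ variables; forms of degree at least three in $n\ge4$ variables. If $r\le\bar N-\bar s-1$, then the tuples that are not clean have codimension at least two in $\bar X^r$.
\end{proposition}

\begin{proof}
Let $g(t)$ be the dimension of the sum of $t$ general tangent spaces of $\bar X$. In the four cases $g(2)$ equals $2(a+b)-4$, $2\bar s$, $2n-1$ and $2n$, so always $g(2)\ge\bar s+4$. Since $g$ increases strictly until it reaches $\bar N$,
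\begin{equation}\label{eq:g}
g(t)-t\ \ge\ \min\{g(2)-2,\ \bar N-t\}\ \ge\ \bar s+2,\qquad 2\le t\le r-1.
\end{equation}

After rescaling and relabelling, a tuple that is not clean has members $y_1,\ldots,y_t$, with $2\le t\le r$, satisfying
\[
\text{(i)}\quad y_1+\cdots+y_t\in\bar X\qquad\text{or}\qquad\text{(ii)}\quad y_2+\cdots+y_t\in T_{y_1}.
\]
For $t=2$, either condition forces $y_1$ and $y_2$ to be proportional in all factors but one, or proportional in the case of forms. This has codimension at least two.

Let $t\ge3$. Suppose that an irreducible component $S\subset\bar X^t$ of the set defined by (i) or (ii) has an image of codimension at most one in $(\PP\bar X)^t$. At a general point $\by\in S$, the tangent space of $S$ and the $t$ rescaling directions span a subspace $K$ of codimension at most one in the external direct sum $\bigoplus_jT_{y_j}$.

In case (i), summation maps $K$ into $T_y+\spn\by$, where $y=\sum_jy_j$. In case (ii), the set $S$ is invariant under rescaling $y_1$, and by (\ref{eq:II}) summation maps the vectors of $K$ with first component zero into $T_{y_1}+\spn\by$. Each of these two target spaces has dimension at most $\bar s+t-1$. So in both cases $\dim\sum_jT_{y_j}\le\bar s+t$.

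On the other hand, the image of $S$ has codimension at most one, so omitting a suitable point leaves $t-1$ general points. Thus $g(t-1)\le\bar s+t$, contradicting (\ref{eq:g}).
\end{proof}

\subsection{The Two Conjectures}

Call a regular tuple \emph{ordinary} if there are a flattening and a neighborhood of the tuple in $X^r$ throughout which $\bar\bx$ is clean and one fixed condition of the following two holds:
\begin{itemize}
\item[(A)] $\gamma_1,\ldots,\gamma_r$ are independent;
\item[(B)] $\bx$ is curved and no two of the $\gamma_j$ are proportional.
\end{itemize}

\begin{proof}[Proof of Theorems \ref{thm:segre} and \ref{thm:veronese}]
Proposition \ref{prop:criterion} will show that it is enough to find a point with two different regular decompositions such that, near one of them, all tuples outside an algebraic set of codimension two are ordinary. Such a point is nonzero, because the members of a regular tuple are independent.

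Consider first parts (a). For general tables with $k\le4$, the three largest factors have dimension at least $5$ by (\ref{eq:large}), and we start from $z_0$. For $k\ge5$, and for forms, we start from the examples of Section \ref{sec:seeds}. For cubics, the hypothesis $N/n\ge9n+9$ guarantees the six variables needed. By Lemma \ref{lem:regular} we obtain a point of $V$ with two different regular decompositions of length $r_0$, where $r_0=5$ or $r_0=r_k$. Add the same $r-r_0$ general terms to both. They remain different, and they remain regular by Lemma \ref{lem:BC} with $u=r_0s$.

For each flattening we have $\dim W\le s$, so $\bar N\ge N/s$ and $r\le\bar N-\bar s-1$. Proposition \ref{prop:clean} therefore applies to each of them. Together with Proposition \ref{prop:curved}, it shows that outside an algebraic set of codimension two every tuple is curved, and is clean for all flattenings. The tuples that have two proportional $\gamma_j$ in every flattening also have codimension at least two. All remaining tuples are ordinary, by (B).

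For Theorem \ref{thm:segre}(b), the hypothesis implies $a+b\ge7$, and we may assume $b\ge4$. Add to $z_0$ a further $r-5$ general terms. Since $r\le c$, condition (A) holds near each of the six resulting decompositions. To see that they are regular we use Lemma \ref{lem:regular}(ii). Adding general points of $\bar X$ keeps a sum direct as long as there is room, and $\bar s+r-1\le ab$. By (\ref{eq:transversal}), it only remains to check that $T_y\cap M_0=0$ for a general $y=\alpha\otimes\beta$. Here $\beta\notin\CC^3$, so $T_y\cap(\CC^a\otimes\CC^3)=\alpha\otimes\CC^3$. This space meets $M_0$ trivially, since $M_0$ contains just six rank one matrices up to scale. Proposition \ref{prop:clean} supplies cleanness outside codimension two.

For Theorem \ref{thm:veronese}(b), take the quartic of Lemma \ref{lem:elliptic} and the flattening $\bar V=W=S^2\CC^n$. Condition (A) holds near its decompositions. Proposition \ref{prop:clean} applies because $\binom{n+1}2-n-1\ge9$.
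\end{proof}

\begin{proposition}\label{prop:criterion}
Let $z$ have two different regular decompositions $\bx^0,\bx^1\in X^r$. Suppose that near $\bx^0$ all tuples outside an algebraic set of codimension two are ordinary. Then $Y_r$ is neither normal nor Cohen--Macaulay at $z$.
\end{proposition}

\begin{proof}
Let $B$ be the branch determined by $\bx^0$, taken as a closed submanifold of a small neighborhood of $z$. For $w\in B$, let $\bx(w)$ be its decomposition near $\bx^0$. Call $w$ \emph{ambiguous} if there is a sequence in $X^r$ whose sums tend to $w$ and no subsequence of which converges to a reordering of $\bx(w)$.

If $\bx^1$ determined the same branch $B$, then all points of $B$ near $z$ would be ambiguous. Also, a point of $B$ that lies on another branch is a limit of sums outside $B$, so it is ambiguous. By Lemma \ref{lem:hartshorne}, it is therefore enough to show that no submanifold $Z\subset B$ of codimension one consists of ambiguous points.

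Suppose that $Z$ does. After shrinking it, we may assume that all $\bx(w)$ with $w\in Z$ are ordinary, for the same flattening and the same condition (A) or (B). Let
\[
\mathcal L\subset V\times\mathrm{Gr}(r,V)\times\mathrm{Gr}(rs,V)\times\mathrm{Gr}(r,\bar V)
\]
be the closure of the set of quadruples $\bigl(\sum_jx_j,\spn\bx,T(\bx),\spn{\bar\bx}\bigr)$, where $\bx$ is regular and $\bar\bx$ is independent. Every $(w,\Lambda,T,M)\in\mathcal L$ satisfies the closed conditions
\begin{equation}\label{eq:closed}
w\in\Lambda\subset T,\qquad\Lambda\subset M\otimes W.
\end{equation}

For $w\in Z$, take a sequence showing that $w$ is ambiguous. After a small perturbation its members define quadruples, and a subsequence of these converges to some $(w,\Lambda,T,M)\in\mathcal L$. Since $\bar\bx(w)$ is clean, Lemma \ref{lem:limit} gives
\begin{equation}\label{eq:differ}
M\ne\spn{\bar\bx(w)}.
\end{equation}
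The points of $\mathcal L$ over $Z$ that satisfy (\ref{eq:differ}) thus form a locally closed analytic set mapping onto $Z$. This set is a countable union of manifolds, and by Sard's theorem the map is a submersion at some point of one of them. Shrinking $Z$ again, we may therefore choose $\Lambda$, $T$ and $M$ as holomorphic functions of $w\in Z$.

We will show that $M$ contains every $\bar x_j$, where $\bx=\bx(w)$. This contradicts (\ref{eq:differ}). Under (A) it follows at once from $w\in M\otimes W$, so assume (B).

Lemma \ref{lem:derivative} below says that the derivatives of a holomorphic section of $\Lambda$ lie in $T$. Applied to the section $w$, it gives $T_wZ\subset T$. Since $T_wZ$ is a hyperplane in $T_wB=T(\bx)$,
\begin{equation}\label{eq:one}
\dim\bigl(T+T(\bx)\bigr)/T(\bx)\le1.
\end{equation}
Hence $\Lambda_0=\Lambda\cap T(\bx)$ has dimension at least $r-1$. We shrink $Z$ so that this dimension is constant.

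Any vector of $\Lambda_0$ extends to a local holomorphic section $v$ of $\Lambda_0$. Write $v=\sum_jv_j$ with $v_j\in T_{x_j}$ holomorphic. Fix $j$, and let $\delta$ lie in $T_{x_j}\cap T_wZ$, which has codimension at most one in $T_{x_j}$. Moving $w$ in the direction $\delta$ moves only $x_j$, to first order. So by (\ref{eq:II}),
\[
\partial_\delta v\equiv\II_{x_j}(v_j,\delta)\pmod{T(\bx)}.
\]
The left side lies in $T$. By (\ref{eq:one}), the map $\II_{x_j}(v_j,\cdot)$ has rank at most $2$ modulo $T(\bx)$. Since $\bx$ is curved, $v_j\in\spn{x_j}$. We conclude that $\Lambda_0\subset\spn\bx$.

Thus $\Lambda_0=\{\sum_j\lambda_jx_j:\sum_j\mu_j\lambda_j=0\}$ for some vector $\mu$, possibly zero, and $\sum_j\mu_j=0$ because $w\in\Lambda_0$. If $\mu_j=0$, then $x_j\in\Lambda$, and (\ref{eq:closed}) gives $\bar x_j\in M$. Otherwise $\mu_i\ne0$ for some $i\ne j$, and
\[
\mu_i\,\bar x_j\otimes\gamma_j-\mu_j\,\bar x_i\otimes\gamma_i\ \in\ M\otimes W.
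\]
As $\gamma_i$ and $\gamma_j$ are independent, we again get $\bar x_j\in M$.
\end{proof}

\begin{lemma}\label{lem:derivative}
Let $(w,\Lambda,T,M)$ be a holomorphic map from a manifold $Z$ to $\mathcal L$, and let $v\colon Z\to V$ be holomorphic with $v\in\Lambda$ everywhere. Then $dv$ takes values in $T$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset V\times V^*$ be the closure of the union of the spaces $\spn\bx\times T(\bx)^\perp$ over all regular $\bx$. These spaces form a vector bundle over the regular tuples. The one-form $h(dv)$ on $V\times V^*$ pulls back to zero on this bundle, because the derivative of $\sum_j\lambda_jx_j$ lies in $T(\bx)$. By generic smoothness, the form vanishes on a dense open subset of the smooth part of $\mathcal N$.

By \citet{Whitney65}, $\mathcal N$ has a stratification in which the tangent space to a stratum at a point is contained in every limit there of tangent spaces to the open stratum. So the form vanishes on every stratum. A holomorphic map from a connected manifold to $\mathcal N$ sends a dense open set into a single stratum, and hence pulls the form back to zero.

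Taking limits shows that $\Lambda\times T^\perp\subset\mathcal N$ at every point of $\mathcal L$. Therefore $h(dv)=0$ for every local holomorphic section $h$ of $T^\perp$, as required.
\end{proof}

\begin{remark}
The obstruction in Lemma \ref{lem:hartshorne} depends only on the underlying set. In the cases covered by the two theorems, no scheme supported on $Y_r$ is Cohen--Macaulay. In particular, $Y_r$ is not a set-theoretic complete intersection, even locally.
\end{remark}

Our results leave out $r=4$ for general tables, $r<r_k$ for forms, ternary forms, and the values of $r$ closest to the generic rank. Some restriction of the last kind is necessary, since a secant hypersurface is Cohen--Macaulay.

\begin{question}
Is $Y_4$ Cohen--Macaulay for every format of general tables?
\end{question}

\begin{question}
For large cubical or binary formats, is $Y_r$ ever Cohen--Macaulay when $r\ge5$ and its codimension is at least two?
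\end{question}

\section{Conclusions}

We have shown that the Cohen--Macaulay conjectures for secant varieties of Segre and Veronese embeddings are false, and that in large formats they fail for all but a small proportion of the values of $r$. A small table with several isolated decompositions creates several branches, and these persist when levels, variables or classes are added. Symmetry under relabelling of the classes is the main step in showing that the branches cannot meet in codimension one.

On the algebraic side, methods for finding equations that rely on the Cohen--Macaulay property cannot be extended to general $r$. On the statistical side, a generically identifiable latent class model can be singular at a strictly positive table whose classes are distinct and whose Fisher information has full rank. A check of the information matrix at one fitted parameter value will not detect such a point.

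\begin{thebibliography}{99}

\bibitem[Blomenhofer and Casarotti(2023)]{BC23}
Blomenhofer, A.~T. and Casarotti, A. (2023). Nondefectivity of invariant secant varieties. arXiv:2312.12335.

\bibitem[Bocci and Chiantini(2013)]{BC13}
Bocci, C. and Chiantini, L. (2013). On the identifiability of binary Segre products. \emph{J. Algebraic Geom.}, 22, 1--11.

\bibitem[Catalisano et~al.(2008)]{CGG08}
Catalisano, M.~V., Geramita, A.~V. and Gimigliano, A. (2008). On the ideals of secant varieties to certain rational varieties. \emph{J. Algebra}, 319, 1913--1931.

\bibitem[Chiantini and Ciliberto(2002)]{CC02}
Chiantini, L. and Ciliberto, C. (2002). Weakly defective varieties. \emph{Trans. Amer. Math. Soc.}, 354, 151--178.

\bibitem[Chiantini and Ciliberto(2006)]{CC06}
Chiantini, L. and Ciliberto, C. (2006). On the concept of $k$-secant order of a variety. \emph{J. London Math. Soc.}, 73, 436--454.

\bibitem[Chiantini et~al.(2014)]{COV14}
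Chiantini, L., Ottaviani, G. and Vannieuwenhoven, N. (2014). An algorithm for generic and low-rank specific identifiability of complex tensors. \emph{SIAM J. Matrix Anal. Appl.}, 35, 1265--1287.

\bibitem[Chiantini et~al.(2017)]{COV17}
Chiantini, L., Ottaviani, G. and Vannieuwenhoven, N. (2017). On generic identifiability of symmetric tensors of subgeneric rank. \emph{Trans. Amer. Math. Soc.}, 369, 4021--4042.

\bibitem[Choi et~al.(2025)]{CLPS25}
Choi, D., Lacini, J., Park, J. and Sheridan, J. (2025). Singularities and syzygies of secant varieties of smooth projective varieties. Preprint.

\bibitem[Fienberg et~al.(2007)]{FHRZ07}
Fienberg, S.~E., Hersh, P., Rinaldo, A. and Zhou, Y. (2007). Maximum likelihood estimation in latent class models for contingency table data. arXiv:0709.3535.

\bibitem[Furukawa and Han(2021)]{FH21}
Furukawa, K. and Han, K. (2021). On the singular loci of higher secant varieties of Veronese embeddings. arXiv:2111.03254.

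\bibitem[Geramita(1996)]{Geramita96}
Geramita, A.~V. (1996). Inverse systems of fat points: Waring's problem, secant varieties of Veronese varieties and parameter spaces for Gorenstein ideals. In \emph{The Curves Seminar at Queen's, Vol.~X}, Queen's Papers in Pure and Appl. Math., 102, 2--114.

\bibitem[Hartshorne(1962)]{Hartshorne62}
Hartshorne, R. (1962). Complete intersections and connectedness. \emph{Amer. J. Math.}, 84, 497--508.

\bibitem[Kanev(1999)]{Kanev99}
Kanev, V. (1999). Chordal varieties of Veronese varieties and catalecticant matrices. \emph{J. Math. Sci.}, 94, 1114--1125.

\bibitem[Landsberg and Weyman(2007)]{LW07}
Landsberg, J.~M. and Weyman, J. (2007). On the ideals and singularities of secant varieties of Segre varieties. \emph{Bull. London Math. Soc.}, 39, 685--697.

\bibitem[Micha{\l}ek et~al.(2015)]{MOZ15}
Micha{\l}ek, M., Oeding, L. and Zwiernik, P. (2015). Secant cumulants and toric geometry. \emph{Int. Math. Res. Not.}, 2015, 4019--4063.

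\bibitem[Oeding(2016)]{Oeding16}
Oeding, L. (2016). Are all secant varieties of Segre products arithmetically Cohen--Macaulay? arXiv:1603.08980.

\bibitem[Oeding and Sam(2016)]{OS16}
Oeding, L. and Sam, S.~V. (2016). Equations for the fifth secant variety of Segre products of projective spaces. \emph{Exp. Math.}, 25, 94--99.

\bibitem[ten Berge(2004)]{tenBerge04}
ten Berge, J.~M.~F. (2004). Partial uniqueness in CANDECOMP/PARAFAC. \emph{J. Chemometrics}, 18, 12--16.

\bibitem[Whitney(1965)]{Whitney65}
Whitney, H. (1965). Tangents to an analytic variety. \emph{Ann. of Math.}, 81, 496--549.

\end{thebibliography}

\end{document}
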